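\documentclass{amsart}
\usepackage{amsfonts, amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sk}{\operatorname{Sk}}
\newcommand{\Kh}{\operatorname{Kh}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\PMod}{\operatorname{PMod}}
\newcommand{\cx}[1]{[\![#1]\!]}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Rotation systems and the smooth classification of Weinstein 4-manifolds}
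\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

A $4$-manifold can be written down as a Kirby diagram, as the monodromy of a Lefschetz fibration, or as a trisection or multisection diagram~\cite{GK,IN}. Each of these descriptions has a version adapted to Weinstein structures~\cite{Gom98,LP}, the newest being the multisections with divides of Islambouli and Starkston~\cite{IS}. In every case the basic problem is to tell when two diagrams describe the same manifold. Islambouli and Starkston ask for a sufficient set of moves, and for Lefschetz fibrations on Weinstein homotopic domains such a set was found by Breen, Honda and Huang~\cite{BHH}. The moves include stabilization, so they leave open how much of the monodromy is an invariant of the manifold. When the fundamental group is large the answer can be all of it, as for suitable plane curve complements~\cite{ACC}. Within a simply connected homeomorphism type, the known invariants recover far less. Gauge theory classifies elliptic surfaces by the multiplicities of their fibers~\cite[Section 3.3]{GS}, and from a knot surgery it recovers the Alexander polynomial of the knot~\cite{FS}.

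This article gives a complete smooth classification of a large class of simply connected Weinstein domains whose parameters are spherical braids. The homeomorphism type of such a domain forgets the braids entirely. We show that its diffeomorphism type remembers them, up to the evident ambiguity of overall conjugation. The parameters are the following. By a \emph{rotation} we mean a diffeomorphism of $S^2$ conjugate to $z\mapsto \zeta z$ for a root of unity $\zeta\neq 1$.

\begin{definition}\label{def:system}
Let $S\subset S^2$ be a finite set with a distinguished point $*$. A \textbf{rotation system} on $S$ is a list $\iota=(S_v,\iota_v)_{v=1}^r$, with $r\geq 2$, such that
\begin{itemize}
\item $*\in S_v\subset S$ and $|S_v|\geq 4$;
\item $\iota_v$ is a mapping class of $(S^2,S_v)$, represented by a rotation whose two fixed points lie in $S_v$.
\end{itemize}
Two systems $\iota,\iota'$ have the same \textbf{type} if they have the same sets $S_v$, and $\iota_v$ and $\iota'_v$ induce the same permutation of $S_v$ for all $v$. In this case an \textbf{equivalence} from $\iota$ to $\iota'$ is a mapping class $\psi$ of $(S^2,S)$, of either orientation, which fixes $S$ pointwise and satisfies
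\[\psi_v\,\iota_v\,\psi_v^{-1}=\iota'_v\qquad\text{for all }v.\]
Here $\psi_v$ is obtained from $\psi$ by forgetting the points outside $S_v$.
\end{definition}

The main result is the following Torelli-type theorem.

\begin{theorem*}
A rotation system $\iota$ determines a compact simply connected $4$-manifold $W(\iota)$ which admits a Weinstein structure. If $\iota$ and $\iota'$ have the same type, then $W(\iota)$ and $W(\iota')$ are homeomorphic. They are diffeomorphic if and only if $\iota$ and $\iota'$ are equivalent. Moreover, every diffeomorphism induces an equivalence, and every equivalence is induced by a diffeomorphism.
\end{theorem*}

The manifold $W(\iota)$ is the complement of a configuration of spheres in a blowup of $S^2\times S^2$. It consists of a planar Lefschetz fibration together with some Weinstein $2$-handles, and conjugating one $\iota_v$ by a pure braid amounts to conjugating one block of the monodromy. The proof shows that if two of these manifolds of the same type are merely diffeomorphic, then their fibrations are related by conjugation and deformation, without any stabilization.

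Since the theorem accounts for the diffeomorphisms as well as the manifolds, it also computes quotients of mapping class groups. Baraglia~\cite{Bar} and Konno~\cite{Kon} found closed simply connected $4$-manifolds whose smooth mapping class groups have infinitely generated abelian quotients. For manifolds with boundary we obtain all countable quotients at once.

\begin{theorem*}
There is a simply connected Weinstein domain $W$ of dimension $4$ such that $\pi_0\Diff(W)$ surjects onto a free group of infinite rank.
\end{theorem*}

The obstruction behind both results uses no gauge theory. It comes from a way of projecting surfaces in certain $4$-manifolds to surfaces in a $3$-manifold. Let $M$ be a compact connected oriented $3$-manifold with nonempty boundary, and let $\gamma$ be a union of disjoint simple closed curves in $\partial M$. Let $Z(M,\gamma)$ be obtained from $M\times[-1,1]$ by attaching $2$-handles along $\gamma\times\{0\}$, each with framing $-1$ relative to $\partial M$. These handles may kill the whole fundamental group, but the smooth structure still records it.

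\begin{theorem*}
If two $\pi_1$-injective tori in $M$ become smoothly isotopic in $Z(M,\gamma)$, then their fundamental groups are conjugate in $\pi_1(M)$.
\end{theorem*}

The invariant that proves this takes values in the Bar-Natan skein module of $M$, introduced by Asaeda and Frohman~\cite{AF}; see also~\cite{Kai,HRW}. It is modeled on the skein lasagna modules of Morrison, Walker and Wedrich~\cite{MWW} and on their handle formulas~\cite{MN,MaWW}, although we construct it directly. The treatment of the $(-1)$-framed handles follows the analysis of full twists by Rozansky~\cite{Roz} and Willis~\cite{Wil}, which Manolescu and Neithalath applied to disk bundles~\cite{MN}. Ren and Willis~\cite{RW} were the first to detect compact orientable exotic $4$-manifolds with Khovanov homology, and the idea of working in an extreme homological degree is central to their paper. Distinguishing manifolds by the boundary diffeomorphisms that fail to extend is the method of Akbulut and Ruberman~\cite{AR}. Combined with infinite order corks~\cite{Gom17}, which can be Stein~\cite{Ten}, it gives exotic families indexed by the integers.

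\begin{remark}
The boundary of $W(\iota)$ is used in an essential way, and we prove nothing about closed manifolds. Also, the main theorem classifies the manifolds $W(\iota)$ of a given type. It does not assert that they exhaust the smooth structures on the underlying topological manifold.
\end{remark}

Section~\ref{s:khovanov} constructs the invariant of surfaces in $Z(M,\gamma)$. Section~\ref{s:construction} defines $W(\iota)$ and establishes its Weinstein structure, the homeomorphisms, and the diffeomorphisms coming from equivalences. Section~\ref{s:ladders} shows that every diffeomorphism induces an equivalence, which completes the main theorem. Section~\ref{s:examples} contains examples and the application to mapping class groups, and Section~\ref{s:questions} lists some open problems.

\section{Khovanov homology and thickened 3-manifolds}\label{s:khovanov}

The goal of this section is Theorem~\ref{thm:invariant}, which assigns to a surface in $Z(M,\gamma)$ a combination of surfaces in $M$. Coefficients are in $\Z/2$ throughout the section.

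\subsection{Skein modules of surfaces}

Let $N$ be a compact oriented $3$-manifold and $\Gamma\subset\partial N$ a closed $1$-manifold. The \textbf{Bar-Natan skein module} $\Sk(N,\Gamma)$ is spanned by isotopy classes of compact surfaces in $N$ with boundary $\Gamma$, whose components may carry dots. The relations are as follows.
\begin{itemize}
\item A sphere bounding a ball disjoint from the rest of the surface evaluates to $0$ if it has no dot, and to $1$ if it has one dot.
\item A surface with two dots on one component is zero.
\item If $\Sigma'$ is obtained from $\Sigma$ by compression along an embedded disk, then $\Sigma=\Sigma'_1+\Sigma'_2$, where the two terms have an extra dot on one or the other of the two new disks.
\end{itemize}
We write $\Sk(N)$ when $\Gamma$ is empty.

For a surface $P$, dotted cobordisms in $P\times[0,1]$ modulo these relations form Bar-Natan's category of $P$. A tangle diagram $L$ on $P$ has a cube of resolutions $\cx{L}$, which is a complex over this category~\cite{BN}. If $L$ is a link diagram on $\partial N$, applying $\Sk(N,-)$ to each term gives a complex $C(N,L)$. When $N$ is a ball this is the Khovanov complex. A movie of diagrams induces a chain map. When $P$ is a disk and the movie represents an orientable cobordism, the homotopy class of this map depends only on the cobordism up to isotopy rel boundary~\cite{Jac,BN,Kho}. Over $\Z/2$, orientations affect only the gradings.

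The next lemma is a special case of the independence of incompressible surfaces~\cite{AF}.

\begin{lemma}\label{l:tori}
If two $\pi_1$-injective tori $T,T'\subset N$ are equal in $\Sk(N)$, then their fundamental groups are conjugate.
\end{lemma}

\begin{proof}
Set $\lambda(\Sigma)=1$ if $\Sigma$ consists of once-dotted spheres and a single undotted $\pi_1$-injective torus whose group is conjugate to $\pi_1(T)$. Set $\lambda(\Sigma)=0$ otherwise. It suffices to see that $\lambda$ respects the relations, and only the third needs checking.

If the compressing curve is nonseparating, then $\Sigma'_1=\Sigma'_2$ and $\lambda(\Sigma)=0$. If it separates its component into two pieces of positive genus, all three terms vanish. Otherwise the compression cuts off a sphere, and leaves a component with the same genus and the same image in $\pi_1(N)$ as before. If the sphere has at most one dot, the term in which it ends up with exactly one dot has the value $\lambda(\Sigma)$, and the other term has the value $0$. If it has more dots, all terms vanish.
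\end{proof}

\subsection{Full twists}

Let $P_k$ be the diagram in an annulus obtained by closing up the right-handed full twist on $2k$ strands. We grade $\cx{P_k}$ using an orientation with $k$ strands in each direction. All such orientations give the same grading, with $2k^2$ negative crossings. Trivialize the thickened annulus as $S^1\times D^2$ so that $P_k$ is the product of $S^1$ with $2k$ points on a diameter. The product of $S^1$ with a half twist of two adjacent points is a cobordism $\sigma\colon P_k\to P_k$. The product of $S^1$ with an arc joining two new adjacent points is a cobordism $u\colon P_{k-1}\to P_k$. Let $u^\bullet$ be $u$ with a dot on the new annulus. We use the same letters for the chain maps induced by any movies of these cobordisms in the annulus.

\begin{lemma}\label{l:twist}
There are chain maps $\varepsilon_k\colon\cx{P_k}\to\emptyset$ over Bar-Natan's category of the annulus such that $\varepsilon_0$ is the identity and
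\begin{equation}\label{eq:relations}
\varepsilon_k\sigma\simeq\varepsilon_k,\qquad \varepsilon_k u\simeq 0,\qquad \varepsilon_k u^\bullet\simeq\varepsilon_{k-1}.
\end{equation}
\end{lemma}

\begin{proof}
The \emph{through-degree} of a crossingless tangle is the number of arcs running from its bottom to its top. Let $F_m$ be the complex of the right-handed full twist on $m$ strands, shifted so that the identity resolution is in degree $0$. We first claim that $F_m$ is homotopy equivalent to a bounded above complex in which
\begin{equation}\label{eq:bound}
\text{tangles of through-degree $j$ occur only in degrees}\leq (m^2-j^2)/2.
\end{equation}
This is clear for $m\leq 1$, and we use induction on $m$. Let $\Pi$ be the dual of the Cooper--Krushkal projector~\cite{CK}. It lies in degrees $\leq 0$, its degree $0$ term is the identity tangle, and its other terms have through-degree less than $m$. Its composite with any tangle of through-degree less than $m$ is contractible. The identity tangle is homotopy equivalent to the total complex of $\Pi\to\Pi^{<0}$, all of whose terms lie in degrees $\leq 0$. Compose this with $F_m$.

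All resolutions in $F_m$ but the identity have through-degree less than $m$. So $F_m\Pi\simeq\Pi$, which satisfies~\eqref{eq:bound}. After removing circles, a term of $\Pi^{<0}$ of through-degree $l$ factors as $ab$, where $b$ consists of caps and $a$ of cups. Pulling one cup through $F_m$ takes $2(m-2)$ Reidemeister~II moves and two Reidemeister~I moves, and shifts degrees by $2m-2=(m^2-(m-2)^2)/2$. Thus $F_m\,ab$ is homotopy equivalent to $aF_lb$ shifted up by $(m^2-l^2)/2$. By induction this also satisfies~\eqref{eq:bound}. Making these replacements term by term proves the claim.

Now let $m=2k$ and shift down by $2k^2$. We obtain a complex $Y$ in degrees $\leq 0$, whose terms $Y^0$ and $Y^{-1}$ have through-degree zero, and whose closure is homotopy equivalent to $\cx{P_k}$. The closures of $Y^0$ and $Y^{-1}$ consist of circles that are trivial in the annulus, and closed surfaces in a solid torus evaluate to scalars. Therefore homotopy classes of chain maps $\cx{P_k}\to\emptyset$ of homological degree zero are the same in the annulus and in the plane: they are the linear functionals on $\Kh^0(P_k)$. So it suffices to work with these functionals, and we may use planar functoriality.

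For a crossingless matching $a$ of $2k$ points let $\bar a$ be its reflection. As in~\cite{Roz}, consider the bar complex
\[
\mathcal B=\Big(\cdots\to\bigoplus_{a,b}a\bar b\otimes\Hom(a,b)\to\bigoplus_a a\bar a\Big),
\]
which ends in degree $0$ and maps to the identity tangle by saddles. The cone of this map lies in degrees $\leq 0$, and its composite with any tangle of through-degree zero is contractible. So its composite with $Y$ is equivalent to a complex in degrees $\leq -2$. It follows that the closures of $Y\mathcal B$ and $Y$ have the same homology in degree $0$. Untwisting gives equivalences $Ya\simeq a$, natural in $a$ up to homotopy. Hence
\[
\Kh^0(P_k)\cong\Big(\bigoplus_a\End(a)\Big)\Big/\big\langle fg+gf \;:\; f\in\Hom(a,b),\ g\in\Hom(b,a)\big\rangle .
\]
The identity of $a$, with dots on some of its $k$ components, corresponds to the class of the $k$ annuli $S^1\times a$ with the same dots. These classes span $\Kh^0(P_k)$.

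Let $\varepsilon_k$ be $1$ on such a class if each annulus has exactly one dot, and $0$ otherwise. This is well defined because it is the symmetric trace on Khovanov's arc algebra~\cite{Kho}. The last two relations in~\eqref{eq:relations} are visible on the spanning classes.

For the first relation, note that $\varepsilon_k$ is supported in quantum degree $-2k$, which is spanned by the fully dotted classes. These classes are all equal. Indeed, suppose $s\colon a\to b$ is a saddle, and let $s^\bullet$ be $s$ with a dot on each of its $k-1$ components. Then $\bar s s^\bullet$ and $s^\bullet\bar s$ are the fully dotted identities of $a$ and $b$, and any two matchings are connected by saddles. So this quantum degree is one-dimensional over $\Z/2$, and the graded automorphism $\sigma$ is the identity on it.
\end{proof}

\subsection{Projecting surfaces to the 3-manifold}

Call a closed oriented surface in $Z(M,\gamma)$ \textbf{balanced} if it has intersection number zero with the cocore of each handle attached along $\gamma$.

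\begin{theorem}\label{thm:invariant}
There is a smooth isotopy invariant $I(\Sigma)\in\Sk(M)$ of balanced surfaces $\Sigma\subset Z(M,\gamma)$ such that $I(\Sigma)=\Sigma$ whenever $\Sigma\subset M\times\{0\}$.
\end{theorem}

\begin{proof}
Write $M$ as a handlebody $H$ with $2$-handles attached along curves $\beta\subset\partial H$ disjoint from $\gamma$. Then $Z(M,\gamma)$ is $H\times[-1,1]$ with $2$-handles attached along $\beta$ and $\gamma$, with framings $0$ and $-1$ relative to $\partial H$. Links in $\partial H\times(-1,1)$ have diagrams on $\partial H$. We choose which end of the interval is on top so that parallel copies of a component of $\gamma$, in the framing of its handle, form a right-handed full twist.

\emph{Step 1: balls.} Let $\Sigma\subset B^3\times(-1,1)$ be an oriented surface whose boundary has a diagram $L$ on $S^2$. An equator splits $L$ as $\bar T\cup T'$, and then $C(B^3,L)=\Hom(\cx T,\cx{T'})$. Viewing $\Sigma$ as a cobordism from $T$ to $T'$ gives a homology class $[\Sigma]$ in this complex.

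The class does not depend on the equator. To see this, choose a point $p\notin L$ on the equator, and view $\Sigma$ as a cobordism from the empty link to the planar diagram $L\subset S^2\setminus\{p\}$. It is the folded cobordism $T\times[0,1]\colon\emptyset\to\bar T\cup T$ followed by the cobordism from $T$ to $T'$. The former has a movie consisting of a birth, a saddle or a Reidemeister~II move for each minimum, maximum or crossing of $T$. By the formulas for these maps in~\cite{BN}, it induces the sum of the identity cobordisms of all resolutions of $T$. So the planar class equals $[\Sigma]$. Thus any two equators through $p$ give the same class, and so all equators do.

\emph{Step 2: handlebodies.} Let $\Sigma\subset H\times(-1,1)$ be a generic oriented surface whose boundary has a diagram $L$ on $\partial H$. Cut $H$ into balls along one or more cross-sections of each $1$-handle. Over each cutting disk $\Sigma$ defines a tangle $T$. The boundary diagram of the cut-open surface consists of the pieces of $L$ and two mirror copies of each $T$.

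Define a map from the complex of this diagram to $C(H,L)$ as follows. If every crossing of every $T$ is smoothed to the same picture in its two copies, glue the surfaces along the disks. Otherwise give zero. This is a chain map, because a saddle can be slid from one side of a cutting disk to the other. Let $[\Sigma]$ be the image of the product of the classes from Step~1.

When a disk divides a ball into two balls, this gluing is composition of morphisms. So it takes the product of the two classes to the class of the union. The gluing maps for different disks commute. Hence adding a cross-section does not change $[\Sigma]$, and $[\Sigma]$ is independent of the cross-sections used. Any isotopy of $\Sigma$ rel boundary, and any movie of diagrams on $\partial H$, can be subdivided into steps each of which misses some cross-section of every $1$-handle. It follows that $[\Sigma]$ is an isotopy invariant, and that attaching a movie in a collar of $\partial H$ acts on $[\Sigma]$ by the chain map of the movie.

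\emph{Step 3: the invariant.} Isotope a balanced surface $\Sigma$ to meet each $2$-handle in parallel copies of the core, and let $\Sigma^\circ=\Sigma\cap(H\times[-1,1])$. The diagram $L$ of $\partial\Sigma^\circ$ consists of parallel copies of the curves $\beta$, and of a copy of some $P_k$ in an annulus around each component of $\gamma$. Cap off the former by parallel disks in the $2$-handles of $M$, and apply $\varepsilon_k$ to the latter. This defines a chain map $C(H,L)\to\Sk(M)$, where the target has zero differential. Let $I(\Sigma)$ be the image of $[\Sigma^\circ]$. If $\Sigma\subset M\times\{0\}$, no crossings occur at any stage, and $I(\Sigma)=\Sigma$.

A generic isotopy of $\Sigma$ is transverse to the cocores except at finitely many tangencies, where two intersection points are born or die. As in~\cite{MN}, $\Sigma^\circ$ therefore changes by isotopies rel boundary and by the following two moves and their inverses.
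\begin{enumerate}
\item A collar $\sigma$ is attached, exchanging two adjacent strands over one handle.
\item Write $\Sigma^\circ$ as a surface with boundary $L\sqcup O$, where $O$ is a small circle, capped by a disk in a collar. The disk is replaced by a pair of pants from $O$ to two new adjacent strands over one handle.
\end{enumerate}
In Bar-Natan's category $O$ is a sum of two copies of the empty diagram, included by the cup and the dotted cup. Their composites with the pair of pants are $u$ and $u^\bullet$, and their composites with the disk are $0$ and $1$. So for the handles along $\gamma$, invariance under both moves is exactly~\eqref{eq:relations}.

For a handle along $\beta$, capping off is the map induced by nested disks bounding concentric circles in a disk. Its composite with $\sigma$ is an isotopic cobordism, and its composites with $u$ and $u^\bullet$ contain an undotted and a dotted sphere. So by planar functoriality it satisfies the same three relations.
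\end{proof}

Together with Lemma~\ref{l:tori}, this gives the third theorem of the introduction.

\begin{corollary}\label{c:tori}
Two $\pi_1$-injective tori in $M\times\{0\}$ which are smoothly isotopic in $Z(M,\gamma)$ have conjugate fundamental groups in $\pi_1(M)$.
\end{corollary}

Adding to $\gamma$ a curve that bounds a disk in $\partial M$ blows up $Z(M,\gamma)$, so the corollary covers blowups as well.

\section{Rotation systems and Weinstein domains}\label{s:construction}

Here we build $W(\iota)$ and prove the constructive assertions of the main theorem.

\subsection{The configuration of spheres}\label{ss:config}

Write $S^2\times S^2=S^2_x\times S^2_y$. On the equator of $S^2_y$ fix a point $y_0$ and the centers of round open disks $U_1,\dots,U_r$, whose closures are disjoint and miss $y_0$. Fix smooth maps $c_v\colon S^2_y\to\CP^1$ which send $U_v$ to $\mathbb C$ by an orientation-preserving diffeomorphism and equal $\infty$ elsewhere. We take them to intertwine reflection in the equator with complex conjugation.

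Let $\iota$ be a rotation system on $S\subset S^2_x$. For each $v$ choose a rotation $J_v$ representing $\iota_v$, a $J_v$-invariant complex structure $j_v$ on $S^2_x$, and an orientation-preserving diffeomorphism $k_v\colon\CP^1\to S^2_x$. Put $g_v=k_vc_v$ and $b_v=k_v(\infty)$. We require the $2r$ points $b_v$ and $J_v(b_v)$ to be distinct and outside $S$. The following spheres will be called \textbf{sections}:
\[
V_a=\{a\}\times S^2_y\quad(a\in S),\qquad \Delta_v=\{x=g_v(y)\},\qquad \Lambda_v=\{x=J_vg_v(y)\}.
\]
The following spheres will be called \textbf{horizontals}:
\[
L_0=S^2_x\times\{y_0\},\qquad L_{v,a}=S^2_x\times\{g_v^{-1}(a)\}\quad(a\in S_v).
\]

Distinct sections meet only over the disks $U_v$. Over $U_v$ all the spheres are holomorphic for $j_v\times g_v^*j_v$ and pairwise transverse, and all sections other than $\Delta_v$ and $\Lambda_v$ are constant. Each of $\Delta_v$ and $\Lambda_v$ crosses each of these constant sections once. The crossing lies on a horizontal exactly when the constant section is $V_a$ with $a\in S_v$. The spheres $\Delta_v$ and $\Lambda_v$ meet each other twice, on $V_a\cap L_{v,a}$ for the two fixed points $a$ of $J_v$. Since $*\in S_v$ for every $v$, the section $V_*$ meets other sections only on horizontals.

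Blow up every point that lies on two or more sections. Let $D$ consist of the proper transforms of the sections and horizontals, together with those exceptional spheres that lie over points of horizontals. We keep the names of the spheres for their proper transforms. Now make \textbf{extra blowups} at general points over the disks $U_v$: at least one on each section other than $V_*$, and at least one on each horizontal other than $L_0$. Replace $D$ by its proper transform. Choose the numbers of extra blowups, depending only on the type of $\iota$, so that
\begin{enumerate}
\item[(i)] the sections and horizontals have pairwise distinct self-intersections, none equal to $-1$;
\item[(ii)] the intersection matrix of the components of $D$ is nondegenerate.
\end{enumerate}
Any sufficiently large and widely spaced numbers will do. For (i), note that $L_0^2=0$ and $V_*^2\leq -2$. For (ii), note that the intersection matrix of $L_0$, $V_*$ and the exceptional spheres in $D$ has determinant $\pm1$.

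Let $X$ be the resulting closed manifold, let $\nu(D)$ be an open regular neighborhood of $D$, and define
\[W(\iota)=X\setminus\nu(D).\]
The configuration $D$ is connected. Any two components meet at most once, transversely and positively, and each component meets at least three others. The group $H_2(X)$ has a basis consisting of the two rulings and the exceptional classes. The classes of the components in this basis depend only on the type of $\iota$, and hence so does the weighted dual graph of $D$.

\begin{proposition}\label{p:realize}
The pair $(X,D)$ is independent of the choices up to diffeomorphism. For every equivalence $\psi$ from $\iota$ to $\iota'$ there is a diffeomorphism $(X,D)\to(X',D')$ which respects the names of the components and restricts to the mapping class $\psi$ on $(L_0,S)$.
\end{proposition}

\begin{proof}
The possible structures $j_v$ are those whose classes in the Teichm\"uller space of $(S^2_x,S_v)$ are fixed by $\iota_v$. Each determines $J_v$, as the unique holomorphic representative of $\iota_v$. The fixed set is connected, since Teichm\"uller geodesics are unique. Hence any two choices of $(j_v,J_v)$ are joined by a smooth path. The same is true of $k_v$, because $\Diff^+(S^2)$ is connected. The conditions on $b_v$ and $J_v(b_v)$, and on the extra blowup points, fail only in codimension two. So any two sets of choices are joined by a smooth family of normal crossing configurations with constant dual graph. Such a family is trivial. A trivialization restricts on $L_0$ to an isotopy fixing $S$.

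If $\psi$ preserves orientation, then $\psi\times\mathrm{id}$ carries a set of choices for $\iota$ to a set of choices for $\iota'$, and it lifts to the blowups. If $\psi$ reverses orientation, the same is true of the product of $\psi$ with reflection in the equator, which is antiholomorphic near the blown-up points. Composing with the trivialization of a family gives the required map.
\end{proof}

\subsection{The Weinstein structure}

\begin{proposition}\label{p:weinstein}
The manifold $W(\iota)$ is simply connected and admits a Weinstein structure.
\end{proposition}

\begin{proof}
Let $W_0$ be the complement of $\nu(D)$ before the extra blowups on the horizontals are made. Projection to $S^2_y$ makes $W_0$ a Lefschetz fibration over a planar surface $B$, which has one boundary circle $\partial_LB$ for each horizontal $L$. The fiber is planar, with one boundary circle for each section. Each vanishing cycle encloses one or two of these circles, so the fibration is allowable. An extra blowup on a horizontal $L$ attaches a $2$-handle to $W_0$ along a meridian of $L$, with framing $-1$ relative to nearby meridians.

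The extra blowups on the sections give vanishing cycles parallel to all but one of the boundary circles of the fiber, so $\pi_1(W_0)=\pi_1(B)$. The $2$-handles kill all but one of the boundary circles of $B$. Hence $W(\iota)$ is simply connected.

By~\cite[Sections 1 and 2]{LVW}, see also~\cite{BVHM}, an allowable Lefschetz fibration over a surface with boundary has a Weinstein structure whose boundary contact structure is supported by the induced spinal open book. Such a contact structure is unique up to isotopy. It is given by the Thurston--Winkelnkemper construction, which on each component $B\times S^1$ of the horizontal boundary produces $\ker(d\theta+K\lambda)$. Here the trivializations and the Liouville form $\lambda$ on $B$ can be prescribed, and $K$ is large.

For each horizontal $L\neq L_0$ choose a section that meets it in $D$. Near the intersection point, the meridians of $L$ are parallel lifts of $\partial_LB$ to the corresponding copy of $B\times S^1$. Since we impose no condition at $\partial_{L_0}B$, we can choose the trivializations so that $\theta$ is constant on all these lifts. For the same reason we can choose $\lambda$ to vanish along a curve parallel to $\partial_LB$ for each $L\neq L_0$. The attaching circles, pushed over these curves, are then Legendrian. Their contact framing is given by $\partial_\theta$, which is the framing by nearby meridians. So the $2$-handles are Weinstein handles.
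\end{proof}

In particular $W(\iota)$ has a bisection with divides, by~\cite{IS}.

\subsection{The homeomorphism type}

Let $W$ be a compact simply connected oriented $4$-manifold with connected boundary. The kernel and cokernel of the map $H_2(W)\to H_2(W)^*$ given by the intersection form are $H_2(\partial W)$ and $H_1(\partial W)$. We use the following case of a theorem of Boyer~\cite[Theorem 0.7 and Proposition 0.8]{Boy}. Suppose $W,W'$ are two such manifolds, both smooth and with odd intersection forms, and $f\colon\partial W\to\partial W'$ is an orientation-preserving homeomorphism. If some isometry $H_2(W)\to H_2(W')$ induces $f_*$ on the kernel and the cokernel, then $f$ extends to a homeomorphism.

\begin{proposition}\label{p:homeo}
If $\iota$ and $\iota'$ have the same type, then $W=W(\iota)$ and $W'=W(\iota')$ are homeomorphic.
\end{proposition}

\begin{proof}
The closures of $\nu(D)$ and $\nu(D')$ are plumbings on the same graph, so there is a diffeomorphism between them which matches the components. Let $f$ be its restriction to the boundary. There is also an isometry $A\colon H_2(X)\to H_2(X')$ which matches the classes of the components.

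The group $H_2(W)$ maps onto the orthogonal complement $D^\perp\subset H_2(X)$. By (ii) this lattice is nondegenerate, so the kernel of the map is the radical $H_2(\partial W)$. The torsion of $H_1(\partial W)$ is therefore $(D^\perp)^*/D^\perp$. As $H_2(X)$ is unimodular, each element of this group is the Mayer--Vietoris boundary $\partial z$ of a class $z\in H_2(X)$. Computed from the side of $\nu(D)$, the class $\partial z$ is determined by the intersection numbers of $z$ with the components. Thus $f_*\partial z=\partial Az$, which means that $A|_{D^\perp}$ induces $f_*$ on the torsion.

Choose splittings $H_2(W)=H_2(\partial W)\oplus D^\perp$ and $H_2(W')=H_2(\partial W')\oplus D'^\perp$, and consider the isometry $f_*\oplus A$. On $H_1(\partial W)$ it agrees with $f_*$ on the torsion subgroup, and by Poincar\'e duality also on the free quotient. The difference is a homomorphism $H_2(\partial W)^*\to(D'^\perp)^*/D'^\perp$. Lift it to $(D'^\perp)^*$ and dualize, to get a homomorphism $D'^\perp\to H_2(\partial W)\cong H_2(\partial W')$. Shearing by this homomorphism, with the appropriate sign, is an isometry which removes the difference.

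Finally, the forms are odd. Let $E$ be the exceptional class of a point of $\Delta_1\cap\Delta_2$, and let $E_1,E_2$ be the classes of extra blowups on $\Delta_1,\Delta_2$. Then $E-E_1-E_2$ lies in $D^\perp$ and has square $-3$. So Boyer's theorem applies.
\end{proof}

\section{Ladders and the classification}\label{s:ladders}

Throughout this section $\iota$ and $\iota'$ have the same type. We first extend a diffeomorphism $W(\iota)\to W(\iota')$ to the closed manifolds, so that it acts on each sphere of $D$. We then use Corollary~\ref{c:tori} to compare its actions on different spheres.

\subsection{Extending over the configuration}

\begin{lemma}\label{l:extend}
Every diffeomorphism $W(\iota)\to W(\iota')$ is isotopic to one that extends to a diffeomorphism $\Phi\colon(X,D)\to(X',D')$. The extension respects the names of the components. It either preserves the orientations of all components or reverses them all.
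\end{lemma}

\begin{proof}
The boundary of $W(\iota)$ is a union of circle bundles $Y_C$, one for each component $C$ of $D$, over spheres with at least three holes. Across each torus between two of them, the fibers from the two sides have intersection number $\pm1$. So this is the JSJ decomposition, and the fibration of each piece is unique up to isotopy~\cite{Wal,Neu}. After an isotopy, the diffeomorphism takes each $Y_C$, minus a collar of its boundary, to a piece of $\partial W(\iota')$ by a fiberwise linear bundle map. It then extends over the corresponding disk bundles.

What remains is a $4$-ball around each double point of $D$, on whose boundary we have a diffeomorphism preserving a Hopf link. Such a diffeomorphism is isotopic, as a map of pairs, to an orthogonal one. So it extends over the ball, preserving the union of the two coordinate disks.

Both $X$ and $X'$ have negative signature, so $\Phi$ preserves orientation, and hence self-intersections. By (i) it respects the names of the sections and horizontals. An exceptional sphere in $D$ is determined by the components it meets. The last statement holds because $D$ is connected and all its double points are positive.
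\end{proof}

The restriction of $\Phi$ to $L_0$ fixes the points $L_0\cap V_a$. So it defines a mapping class $\psi$ of $(S^2_x,S)$ fixing $S$ pointwise, which we call the \textbf{induced class}. It is determined by the outer action on the JSJ vertex group $\pi_1(Y_{L_0})$. Hence it depends only on the isotopy class of the original diffeomorphism, and it is compatible with composition.

\subsection{Ladders}

\begin{definition}
Let $P\to S^2$ be an oriented $S^2$-bundle with two disjoint cross-sections $C_0,C_1$. Let $A\subset S^2$ be a finite set with $|A|\geq 4$, and let $a_0\in A$. Let $R$ be the union of $C_0$, $C_1$ and the fibers over $A$. Blow up some distinct smooth points of $R$, none on the fiber over $a_0$, and let $R_1$ be the proper transform of $R$. Then make any further blowups which lie over $A$ or are disjoint from $R_1$. The total transform $Q$ of $R_1$ in the resulting manifold is a \textbf{ladder}, with \textbf{rails} $C_0$ and $C_1$.
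\end{definition}

The projection identifies each rail, marked at the points where it meets the rest of $Q$, with $(S^2,A)$.

\begin{proposition}\label{p:ladder}
Let $\Phi\colon(X,Q)\to(X',Q')$ be a diffeomorphism between manifolds with ladders which takes $C_i$ to $C'_i$. Let $\varphi_i\colon(S^2,A)\to(S^2,A')$ be its restriction to $C_i$. If $\varphi_1^{-1}\varphi_0$ preserves orientation and fixes $A$ pointwise, then $\varphi_0$ and $\varphi_1$ are isotopic rel $A$.
\end{proposition}

\begin{proof}
Let $M=(S^2\setminus\nu(A))\times S^1$, so that $P\setminus\nu(R)=M\times[-1,1]$. Each blowup of the first kind attaches a $2$-handle along a meridian of $R$, with framing $-1$. The meridians of a fiber are parallel curves on the corresponding torus of $\partial M$. The meridians of the rails are circles $\{\mathrm{pt}\}\times S^1$. We slide them to parallel curves on the torus over $a_0$, which carries no other attaching circle. In both cases nearby meridians give the framing of the torus. Each further blowup either leaves the complement unchanged or blows it up. Thus $X\setminus\nu(Q)=Z(M,\gamma)$ for some $\gamma$, and similarly for $X'$.

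For an essential simple closed curve $c\subset S^2\setminus A$, let $T_i(c)$ be the normal circle bundle of $C_i$ over $c$. Both $T_0(c)$ and $T_1(c)$ are isotopic in $X\setminus Q$ to $c\times S^1\times\{0\}$. Also $\Phi(T_i(c))$ is isotopic in $X'\setminus Q'$ to $T'_i(\varphi_i(c))$. Hence the tori $\varphi_0(c)\times S^1$ and $\varphi_1(c)\times S^1$ are isotopic in $Z(M',\gamma')$. By Corollary~\ref{c:tori} their groups are conjugate in $\pi_1(M')$. So $\varphi_0(c)$ and $\varphi_1(c)$ are freely homotopic up to orientation, and therefore isotopic.

It follows that $\varphi_1^{-1}\varphi_0$ commutes with every Dehn twist. The pure mapping class group of a sphere with at least four marked points is generated by Dehn twists and has trivial center~\cite{FM}, so this class is trivial.
\end{proof}

\begin{lemma}\label{l:ladders}
For each $v$, the configuration $D$ contains ladders with the following data. Each is a union of components of $D$, whose names depend only on the type of $\iota$.
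\begin{enumerate}
\item[(a)] The base is $S^2_x$, the set $A$ is $S_v$, and $a_0=*$. The rails are any one of the pairs $(L_0,L_{v,*})$, $(L_{v,*},\Delta_v)$, $(L_{v,*},\Lambda_v)$.
\item[(b)] The base is $S^2_y$, the set $A$ is $g_v^{-1}(S_v)\cup\{y_0\}$, and $a_0=y_0$. The rails are $(\Delta_v,\Lambda_v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), the sphere $\Delta_v$ or $\Lambda_v$ fails to be a graph over $S^2_x$ only at $b_v$ or $J_v(b_v)$. A small ambient isotopy makes it a graph, without moving the other rail or the fibers over $A$. So in all cases the two rails are cross-sections of a ruling of $S^2\times S^2$.

The rails meet only over $A$, at points which are blown up. Blow up these points first, and contract the proper transform of the fiber through each one. This gives an $S^2$-bundle $P$ in which the rails are disjoint, and $X$ is an iterated blowup of $P$. The proper transforms in $X$ of the components of $R$ belong to $D$. Take as blowups of the first kind all those at smooth points of $R$ away from the fiber over $a_0$.

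Every remaining blowup over $R_1$ is at a double point of $R$ or lies over $a_0$. Each is either the blowup that restores a contracted $V_*$, or the blowup of a point where sections cross on a horizontal. Here we use that there are no extra blowups on $V_*$ or $L_0$, and that $V_*$ meets other sections only on horizontals. In both cases the exceptional sphere belongs to $D$. So the total transform of $R_1$ is a ladder made of components of $D$. Its description uses only the incidences listed in Section~\ref{ss:config}.
\end{proof}

\subsection{Proof of the main theorem}

\begin{theorem}\label{thm:main}
The class induced by any diffeomorphism $W(\iota)\to W(\iota')$ is an equivalence from $\iota$ to $\iota'$, and every equivalence arises in this way.
\end{theorem}

\begin{proof}
The second statement is Proposition~\ref{p:realize}. For the first, let $\Phi$ be as in Lemma~\ref{l:extend}, let $\psi$ be the induced class, and fix $v$. Then $\Phi$ takes each ladder of Lemma~\ref{l:ladders} to the corresponding ladder of $D'$, and it satisfies the hypothesis of Proposition~\ref{p:ladder}.

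By the ladders in (a), the restrictions of $\Phi$ to $L_{v,*}$, $\Delta_v$ and $\Lambda_v$, read in the coordinate $x$, all give the mapping class $\psi_v$ of $(S^2_x,S_v)$. By the ladder in (b), the restrictions of $\Phi$ to $\Delta_v$ and $\Lambda_v$, read in the coordinate $y$, give a single class
\[\chi\colon\big(S^2_y,\,g_v^{-1}(S_v)\big)\to\big(S^2_y,\,(g'_v)^{-1}(S_v)\big).\]
The two coordinates are related by $x=g_v(y)$ on $\Delta_v$, and by $x=J_vg_v(y)$ on $\Lambda_v$. Therefore
\[
\psi_v\,g_v\simeq g'_v\,\chi\qquad\text{and}\qquad\psi_v\,J_v\,g_v\simeq J'_v\,g'_v\,\chi
\]
as maps from $S^2_y\setminus g_v^{-1}(S_v)$ to $S^2_x\setminus S_v$. The map $g_v$ is a homotopy equivalence between these surfaces, so $\psi_vJ_v\simeq J'_v\psi_v$. Homotopic diffeomorphisms of $S^2_x\setminus S_v$ are isotopic, so $\psi_v\iota_v\psi_v^{-1}=\iota'_v$.
\end{proof}

With Propositions~\ref{p:weinstein} and~\ref{p:homeo}, this proves the first theorem of the introduction.

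\section{Examples and mapping class groups}\label{s:examples}

We now apply the classification to some small systems. Write $\PMod(S)$ for the group of orientation-preserving mapping classes of $(S^2,S)$ fixing $S$ pointwise, and $\PMod^\pm(S)$ when both orientations are allowed. Let $S(n)\subset\CP^1$ consist of $0$, $\infty$ and the $n$th roots of unity, with $*=0$. Let $\rho_n$ be the class of $z\mapsto e^{2\pi i/n}z$ on $(\CP^1,S(n))$.

\begin{lemma}\label{l:rigid}
The centralizer of $\rho_n$ in $\PMod(S(n))$ is trivial for $n\geq 2$. Its centralizer in $\PMod^\pm(S(n))$ is trivial for $n\geq 3$.
\end{lemma}

\begin{proof}
The quotient of $(\CP^1,S(n))$ by the rotation is a sphere with three marked points. So $\rho_n$ has a unique fixed point in Teichm\"uller space. A class commuting with $\rho_n$ fixes this point, and so is represented by a conformal or anticonformal automorphism of $\CP^1$ fixing $S(n)$ pointwise. In the first case it is the identity. The second case requires $S(n)$ to lie on a circle, which fails for $n\geq 3$.
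\end{proof}

\subsection{Smooth structures indexed by braids}

\begin{corollary}
Let $|S|\geq 4$, and let $\rho$ be the class of a rotation of $(S^2,S)$ with both fixed points in $S$. Let $C$ be its centralizer in $\PMod^\pm(S)$. For $\beta\in\PMod(S)$ let $W_\beta$ be the manifold of the system $\big((S,\rho),(S,\beta\rho\beta^{-1})\big)$. The $W_\beta$ are mutually homeomorphic, and $W_\beta$ is diffeomorphic to $W_{\beta'}$ if and only if $C\beta C=C\beta'C$. If $\rho=\rho_n$ with $n\geq 3$, this happens only when $\beta=\beta'$.
\end{corollary}

\begin{proof}
All these systems have the same type. An equivalence is an element $\psi\in C$ with $\psi\beta\in\beta'C$. Apply Proposition~\ref{p:homeo}, Theorem~\ref{thm:main} and Lemma~\ref{l:rigid}.
\end{proof}

\subsection{A free quotient of infinite rank}

Let $\Aut(\iota)$ be the group of equivalences from $\iota$ to itself. By Theorem~\ref{thm:main}, the induced class defines a surjective homomorphism $\pi_0\Diff(W(\iota))\to\Aut(\iota)$. The next statement therefore proves the second theorem of the introduction.

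\begin{proposition}
Let $S=S(3)\cup\{-1\}$ and $\iota=\big((S(3),\rho_3),(S(2),\rho_2)\big)$. Then $\Aut(\iota)$ is free of infinite rank.
\end{proposition}

\begin{proof}
By Lemma~\ref{l:rigid}, the first condition on an equivalence $\psi$ says that $\psi$ becomes trivial when $-1$ is forgotten. By the Birman exact sequence, this means that $\psi$ pushes $-1$ along an element of $\pi_1(\CP^1\setminus S(3),-1)$, which is free of rank $4$. Again by Lemma~\ref{l:rigid}, the second condition says that this element dies in $\pi_1(\CP^1\setminus\{0,1,\infty\},-1)$, which is free of rank $2$. So $\Aut(\iota)$ is a nontrivial normal subgroup of infinite index in a free group, and hence is free of infinite rank.
\end{proof}

\section{Questions}\label{s:questions}

Our argument gets its hold on an unknown diffeomorphism through the JSJ decomposition of the boundary. Partial conjugation also makes sense for closed Lefschetz fibrations, where no such starting point is available.

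\begin{question}
Is there a family of homeomorphic closed simply connected symplectic $4$-manifolds whose diffeomorphism types are classified by double cosets in a surface mapping class group?
\end{question}

The invariant $I$ is computed from diagrams on the boundary of a handlebody. In a bisection with divides, crossingless multicurves on a page of the middle handlebody are natural for the contact structures on both sides~\cite{IS}. This suggests using them as the states of a similar invariant.

\begin{question}
Does a bisection with divides of an arbitrary Weinstein domain give smooth isotopy invariants of tori, with values in combinations of multicurves on the page?
\end{question}

For the manifolds $W(\iota)$, the diffeomorphism type determines the fibration up to conjugation and deformation. The proof depends on having enough ladders.

\begin{question}
Suppose two allowable planar Lefschetz fibrations bound the same open book, and their total spaces are diffeomorphic rel boundary. Must their monodromy factorizations be Hurwitz equivalent?
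\end{question}

Finally, Lemma~\ref{l:extend} has no evident analogue for open manifolds.

\begin{question}
If $\iota$ and $\iota'$ have the same type and the interiors of $W(\iota)$ and $W(\iota')$ are diffeomorphic, are $\iota$ and $\iota'$ equivalent?
\end{question}

\end{document}
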